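\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{Computing Absolutely Normal Numbers of\\ Nearly Optimal Discrepancy in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The discrepancy $D_N(x,b)$ of the first $N$ points of $(b^nx \bmod 1)$ measures how quickly a real number $x$ approaches normality in base $b$. We give a deterministic algorithm that outputs, in $n\,\polylog(n)$ steps, the first $n$ bits of a number $x$ with $D_N(x,b)=O(N^{-1+3/\log\log N})$ in every base $b\ge2$. With another setting of its parameter, the algorithm takes $n^{1+o(1)}$ steps and achieves $D_N(x,b)=O((\log N)^8/N)$ in every base. The exponent $-1$ is optimal. The best previous bound for all bases at once was $O(N^{-1/2})$, obtained in exponential time. We also show that, if no rate of convergence is required, time arbitrarily close to $n\log n$ suffices on a multitape Turing machine.
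\end{abstract}

{\bf Keywords:} algorithms, computational complexity, discrepancy, martingales, normal numbers

\section{Introduction}

Borel \cite{Bor} proved in 1909 that almost every real number is {\sl absolutely normal}, that is, normal in every integer base $b\ge2$. A number $x$ is normal in base $b$ exactly when its {\sl discrepancy}
\[
D_N(x,b)=\sup_{Y}\left|\frac{\#\{0\le n<N:\{b^nx\}\in Y\}}{N}-|Y|\right|
\]
tends to $0$, where $Y$ ranges over the subintervals of $[0,1)$. An explicit absolutely normal number can thus be judged by how quickly its digits are computed and by how quickly its discrepancies decay.

The first algorithm, due to Turing (see \cite{BFP}), takes doubly exponential time. Becher, Heiber, and Slaman \cite{BHS} reduced the time for $n$ bits to just above $n^2$, with a discrepancy bound of roughly $1/\log N$ \cite{MST}. Lutz and Mayordomo \cite{LM} then reached {\sl nearly linear time}, $n\,\polylog(n)$, by diagonalizing against Lempel-Ziv martingales. Their theorem gives no rate of convergence.

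Small discrepancy has so far come only from slow algorithms. For almost every $x$, the discrepancy obeys a law of the iterated logarithm at scale $\sqrt{\log\log N/N}$ \cite{Phi}. Levin \cite{Lev79} constructed a number with discrepancy $O((\log N)^3/\sqrt N)$ in every base. Aistleitner, Becher, Scheerer, and Slaman \cite{ABSS} improved this to $O(N^{-1/2})$, using exponential time. They describe $N^{-1/2}$ as a barrier for probabilistic constructions, and they leave open whether it can be attained in polynomial time. For one fixed base much more is known. Levin \cite{Lev99} obtained $O((\log N)^2/N)$, while Schmidt \cite{Sch72} proved that every sequence has discrepancy at least $c\log N/N$ for infinitely many $N$. Bugeaud asked (see \cite{ABSS}) whether the best rate for one base can be achieved in all bases at once.

This paper gives an algorithm with one parameter, two settings of which yield the following (Theorem \ref{thm:main}). Logarithms are in base 2.
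\begin{center}
\begin{tabular}{ll}
time for the first $n$ bits & $D_N(x,b)$, for every $b\ge 2$\\ \hline
$n\,\polylog(n)$ & $O_b(N^{-1+3/\log\log N})$\\
$O(n^{1+5/\log\log n})$ & $O_b((\log N)^8/N)$
\end{tabular}
\end{center}
The first line strengthens the theorem of Lutz and Mayordomo by a rate of convergence with the optimal exponent, and it settles the polynomial time question of \cite{ABSS}. The second answers Bugeaud's question up to a power of $\log N$. To our knowledge, even the existence of a number with discrepancy $o(N^{-1/2})$ in all bases is new. We do not obtain nearly linear time and discrepancy $\polylog(N)/N$ for the same number.

As in \cite{BHS,LM}, the algorithm extends a binary prefix while watching a slowly growing set of bases. Diagonalizing against a martingale keeps its value from rising. To get below $N^{-1/2}$ we must make suitable martingales {\sl fall} by a definite amount in each short block of bits, and the danger is that a move that helps one base harms another equally. The main new tool is a sparse difference operator that cancels all bases but one. It gives a lower bound on the available gain that can be computed from the counts in a single base.

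Several ingredients are borrowed. Controlling Haar coefficients in order to keep discrepancy small is an idea from online thinning and online vector balancing, due to Dwivedi, Feldheim, Gurel-Gurevich, and Ramdas \cite{DFGR} and to Bansal, Jiang, Singla, and Sinha \cite{BJSS}; the latter combine it with a potential function, as we do. Those algorithms receive independent random points. Our searches use the method of conditional expectations \cite{ES}.

Section \ref{sec:count} defines the martingales, and Section \ref{sec:base} shows how to evaluate them online. Section \ref{sec:sep} constructs the operator that separates the bases, and Section \ref{sec:gain} uses it to secure a gain in each block. Section \ref{sec:main} proves the main theorem. Section \ref{sec:fast} gives an independent algorithm that improves the running time of \cite{LM} to $O(f(n)\,n\log n)$ for any computable nondecreasing unbounded $f$. Section \ref{sec:open} states what remains open.

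Except in Section \ref{sec:fast}, time is measured on a log-cost RAM, as in \cite{LM}. We use the standard fact that multiplication, division, and radix conversion of $n$-digit numbers take nearly linear time \cite{BZ}.

\section{Counting Martingales}\label{sec:count}

{\sl Epoch} $k$ produces bits $2^k+1$ through $2^{k+1}$ of $x$. We assume throughout that $k$ exceeds a large absolute constant; earlier bits are set to $0$. The parameter of the algorithm is a nondecreasing integer function $m=m(k)$, computable in time $k^{O(1)}$, with $1\le m\le k/\log k$.

Fix an epoch. Let $B=3+\log^*k$, let $R=B!$, and let $\cB$ be the set of integers in $[2,B]$ that are not perfect powers. Distinct elements of $\cB$ are multiplicatively independent. We write $X\ll Y$ if $|X|\le cY$ for some $c$ depending only on $B$, and $X\asymp Y$ if $X\ll Y\ll X$. Every such $c$ below is bounded by a tower of exponentials in $B$ of fixed height, so $c=(\log k)^{o(1)}$. Constants in $O(\cdot)$ are absolute unless a subscript says otherwise. Put
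\[
K=6k,\qquad \eta=2^{-K},\qquad L=\text{the least power of 2 that is at least }k\log k.
\]
For $b\in\cB$ let $r_b=\lceil k/(m\log b)\rceil$, $q_b=b^{r_b}$, and $k_b=mr_b$. Then
\[
q_b\le B2^{k/m},\qquad 2^k\le b^{k_b}\le 2^{2k}.
\]
Fix a rational $\lambda_b\ge1$ within $2^{-2k}$ of $\log b$, with $\lambda_2=1$, and put $e_b(t)=\fl{t/\lambda_b}$. For $0\le t\le2^{k+2}$ we have $b^{e_b(t)}\asymp2^t$, and
\begin{equation}\label{eq:gap}
e_b(t+K)-e_b(t)\ge k_b .
\end{equation}

The epoch is divided into {\sl blocks}, indexed by the multiples $t$ of $L$ in $[2^k,2^{k+1})$. Block $t$ replaces the dyadic interval $I_t$ of length $2^{-t}$ determined by the first $t$ bits with a dyadic subinterval $I_{t+L}$. The number $x$ is the common point of the closures of these intervals. We call $I_t$ {\sl clean} if its closure meets none of the grids $b^{-e_b(t-K)}\Z$, $b\in\cB$. The base-$b$ positions {\sl active} in block $t$ are
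\[
J_b(t)=\{j: e_b(t-K)<j\le e_b(t+L+K)\}.
\]
There are at most $2L$ of them, and they meet every class modulo $R$. We write $f[I]$ for the mean of a function $f$ over an interval $I$, and $\E f$ for the mean of a periodic function over a period.

Identify a residue modulo $b^l$ with its word of digits $z=z_1\cdots z_l$, the last digit being least significant. Let $V_l$ be the space of functions on $\Z$ of period $b^l$ that sum to zero when the first digit alone varies, and also when the last digit alone varies. For a word $u$ of length $l$ put $\xi_h=\one[z_h=u_h]-1/b$ and
\[
\varphi_u(z)=\xi_1\quad(l=1),\qquad
\varphi_u(z)=\xi_1\,\xi_l\prod_{1<h<l}\one[z_h=u_h]\quad(l\ge2).
\]
The symmetric matrix $(\varphi_u(z))$ is the orthogonal projection onto $V_l$. It is block diagonal, each block being indexed by a {\sl group} of at most $b^2$ words with the same interior digits. Also $|\varphi_u|\le1$ and $\sum_u|\varphi_u(z)|\le4$. Expanding $\prod_h(1/b+\xi_h)$, and collecting terms by the first and last index at which $\xi_h$ is chosen, gives
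\begin{equation}\label{eq:expand}
\one[z=u]-b^{-l}=\sum_{1\le h\le h'\le l}b^{-(h-1)-(l-h')}\,\varphi_{u_h\cdots u_{h'}}(z_h\cdots z_{h'}).
\end{equation}
The coefficients on the right sum to at most $4$.

We keep one counter for each $i=(b,\rho,l,u)$, where $b\in\cB$, $\rho\in\Z/R\Z$, $1\le l\le k_b$, and $u$ is a word of length $l$. Let
\[
\psi_{t,i}(y)=\sum_{j\in J_b(t),\ j\equiv\rho}\varphi_u(\fl{b^jy}),\qquad
H_{t,i}(y)=\sum_{j\in J_b(t),\ j\equiv\rho}|\varphi_u(\fl{b^jy})|.
\]
The means of $\psi_{t,i}$ over dyadic intervals form a signed martingale, whose increment in block $t$ is $v_{t,i}=\psi_{t,i}[I_{t+L}]-\psi_{t,i}[I_t]$. The algorithm uses approximations $\tilde v_{t,i}$ with the following properties, which Section \ref{sec:base} supplies.
\begin{itemize}
\item[(V1)] For fixed $b,\rho,l$, the function $u\mapsto\tilde v_{t,i}$ lies in $V_l$.
\item[(V2)] Only $k^{O(1)}$ of the $\tilde v_{t,i}$ are nonzero, and each is a multiple of $b^{-2}2^{-L}$.
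\item[(V3)] $\sum_i|\tilde v_{t,i}-v_{t,i}|\le\eta$.
\end{itemize}
The {\sl counter} $d_{t,i}$ is the sum of $\tilde v_{t',i}$ over the blocks $t'<t$ of the epoch.

\begin{lemma}\label{lem:disc}
Let $\Delta\ge L$. Suppose that the epoch produces only clean intervals and that $|d_{t,i}|\le2\Delta$ throughout. Let $b\in\cB$ and $b^s\le B$. If $J$ is an interval of integers $n$ with $2^k<n\log b^s\le2^{k+1}$, and $Y\subseteq[0,1)$ is an interval, then
\[
\#\{n\in J:\{b^{sn}x\}\in Y\}-|J|\,|Y|\ll k\Delta .
\]
\end{lemma}

\begin{proof}
Write $f_j(y)=\varphi_u(\fl{b^jy})$. A position $j$ is active in consecutive blocks, so its contribution to $\sum_{t'<t}v_{t',i}$ telescopes to $f_j[I_{t_2}]-f_j[I_{t_1}]$ for some $t_1<t_2$. For all but $O(L)$ of the contributing positions, $j>e_b(t_1+K)$ and $j\le e_b(t_2-K)$. The first inequality gives $f_j[I_{t_1}]\ll\eta$, since $f_j$ has mean zero on each $b$-adic interval of length $b^{1-j}$. The second gives $f_j[I_{t_2}]=f_j(x)$, since $I_{t_2}$ is clean. By (V3),
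\[
d_{t,i}=\sum_{e_b(2^k)<j\le e_b(t),\ j\equiv\rho}f_j(x)+O(L).
\]
Since $s$ divides $R$, it follows that $\sum_{n\in J}f_{sn+h}(x)\ll\Delta$ for $1\le h\le k_b$. By \eqref{eq:expand}, the counting error is $\ll\Delta$ for each $b$-adic interval of length at least $b^{-k_b}$. Finally, $Y$ is a disjoint union of at most $2bk_b$ such intervals and of subsets of two $b$-adic intervals of length $b^{-k_b}$, and $|J|b^{-k_b}\le2$.
\end{proof}

\section{Base Change}\label{sec:base}

A {\sl table} is a function on $\Z$ of period $b^l$, $l\le k_b$, whose values are rationals of $k^{O(1)}$ bits with a common denominator. We store a default value and a $b$-ary tree of the exceptional entries, with subtree sums. Changing one entry, or summing the table over an interval, takes $k^{O(1)}$ steps.

An {\sl elementary function} of block $t$ is either $h(\fl{b^jy})$, for a table $h$ and $j\in J_b(t)\cup J_b(t+L)$, or the indicator of the set of points within a given distance of $b^{-j}\Z$, for $j\in J_b(t)$. A {\sl grid point} is a multiple of $b^{-j}$ with $b\in\cB$ and $j\in J_b(t)$. Grid points are numbered from a multiple of $b^{-e_b(t-2K)}$ near $I_t$. Those in $I_t$ then have $O(L)$-bit indices, and by \eqref{eq:gap} the numbering preserves residues modulo $b^{k_b}$.

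\begin{lemma}\label{lem:base}
With online preprocessing that costs $2^kk^{O(1)}$ steps per epoch, each of the following takes $k^{O(1)}$ steps in block $t$.
\begin{enumerate}
\item Computing $f[I]$ to within $2^{-L}\max|f|$, where $f$ is elementary and $I\subseteq I_t$ has grid points as endpoints and length at least $2^{-t-L}$.
\item Computing $\tilde v_t$ with properties (V1)--(V3), once $I_{t+L}$ is known.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_t$ be the left endpoint of $I_t$, and let $o_b=e_b(t-2K)$. We first compute $b^{o_b}2^{-t}$, and $b^{o_b}x_t$ modulo 1, to within $2^{-10L}$. The former comes from repeated squaring with $O(L)$-bit mantissas. For the latter we use the doubling scheme of online multiplication \cite{FS}.

The binary expansion of $t$ splits the first $t$ bits into at most $k+1$ segments $(a,a+h]$, where $h\ge L$ is a power of 2, $2h$ divides $a$, and $a+h\le t<a+2h$. Such a segment contributes $A2^{-a-h}$ to $x_t$, for an integer $A<2^h$. When the segment is first needed in the epoch, put $j_0=e_b(a+h-2K)$ and compute $b^{j_0}2^{-a-h}$ to $O(h)$ bits by repeated squaring. Multiply by $A$, and convert the fractional part to $O(h)$ digits in base $b$. This costs $hk^{O(1)}$ steps. For every $t$ that uses the segment we have $b^{o_b-j_0}\ll2^h$, so the segment's contribution to $b^{o_b}x_t$ modulo 1 can be read from these digits to within $2^{-11L}$. The segments used in the epoch have total length $O(k2^k)$.

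By \eqref{eq:gap}, an elementary function in base $b$ is a 1-periodic function of $b^{o_b}y$. It has at most $2^{3L}$ jumps in $I_t$. Our approximations locate these jumps, and all grid points, to within $2^{-9L}|I_t|$. Using them therefore changes $f[I]$ by less than $2^{-2L}\max|f|$. The approximate integral is one interval sum in a table plus two end terms, or has a closed form in the case of an indicator. This proves 1.

The vector $(\varphi_u(\fl{b^jy}))_u$ has integral zero over each $b$-adic interval of length $b^{1-j}$. Its mean over any interval is thus a combination of at most $2b$ vectors $(\varphi_u(z))_u$. Each of these lies in $V_l$ and has at most $b^2$ nonzero entries. Compute the coefficients from the approximations above and round them to multiples of $2^{-L}$. The total error is $k^{O(1)}2^{-L}\le\eta$, which proves 2.
\end{proof}

\section{Separating the Bases}\label{sec:sep}

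A {\sl fair function} for block $t$ is a sum $G=\sum_{b\in\cB}G_b$, where
\[
G_b(y)=\sum_{j\in J_b(t)}g_{b,j}(\fl{b^jy}),\qquad g_{b,j}=\sum_{l=1}^{k_b}a_{b,j,l},\qquad a_{b,j,l}\in V_l,
\]
and $a_{b,j,l}$ depends on $j$ only through its class modulo $R$. A number $M>0$ {\sl bounds} $G$ if $\sum_{b,j,l}\max|a_{b,j,l}|\le M$. In this section we recover the jumps of a single $g_{\beta,j}$ from a few local means of $G$.

Polynomials in $X$ act on sequences by $(Xf)(n)=f(n+1)$. For a polynomial $\theta$, let $|\theta|$ be obtained by taking absolute values of the coefficients, and let $\|\theta\|=|\theta|(1)$. Our first lemma writes a first difference in terms of higher differences at dyadic scales, in the manner of Marchaud's inequality \cite{DL}.

\begin{lemma}\label{lem:poly}
For each $\sigma\ge2$ there are explicit rational polynomials $S_0,S_1,\ldots$, of degree less than $\sigma$, such that $\|S_i\|\le2(4\sigma)^\sigma2^{-i}$ and
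\[
\Big\|\sum_{i<K}S_i(X^{2^i})(X^{2^i}-1)^\sigma-(X-1)\Big\|\le2^\sigma\eta .
\]
\end{lemma}

\begin{proof}
Let $T_i=\sum_{h<\sigma}\binom{2^{-i}}{h}(X^{2^i}-1)^h$. Then $T_0=X$. Since $|\binom{2^{-i}}{h}|\le2^{-i}$ for $h\ge1$, we have $\|T_i-1\|\le2^{\sigma-i}$. Both $T_i$ and $T_{i+1}$ are polynomials in $Y=X^{2^i}$ of degree at most $2\sigma-2$, and both equal $Y^{2^{-i}}+O_\sigma(|Y-1|^\sigma)$ near $Y=1$. Hence $T_i-T_{i+1}=S_i(Y)(Y-1)^\sigma$ for a polynomial $S_i$. Each division by $Y-1$ replaces the coefficients by partial sums, up to sign, and so multiplies the norm by at most $2\sigma$. This bounds $\|S_i\|$. The sum in the statement telescopes to $X-T_K$.
\end{proof}

The next lemma, proved by a gap argument, provides translations that are almost periods in one base and act in a prescribed way in another.

\begin{lemma}\label{lem:gap}
Given $\beta\in\cB$, we can find in $k^{O(1)}$ steps an integer $\tau\in[t+L/2,\,t+5L/8]$ with the following property. Put $P_b=b^{-e_b(\tau-3K)}$. For each $b\in\cB\setminus\{\beta\}$ there is a reduced fraction $u/v$, which we also find, with
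\[
2^{6K}\le v\le2^{L/8},\qquad |P_\beta/P_b-u/v|\le2/v^2 .
\]
\end{lemma}

\begin{proof}
Let $\zeta=k\lceil\sqrt{\log k}\,\rceil$, and try $\tau=t+L/2+i\zeta$ for $i=1,\ldots,B$. For each $b\ne\beta$, approximate $\alpha=P_\beta/P_b\asymp1$ to within $2^{-L}$, and expand the approximation in a continued fraction. A convergent with denominator in $[2^{6K},2^{L/8}]$ is what we need. If there is none, say that $b$ {\sl fails} at $\tau$. In that case the last convergent with denominator below $2^{6K}$ gives positive integers $u,v\ll2^{6K}$ with $\alpha-u/v\ll2^{-L/8}$.

Suppose that $b$ fails at two of our values $\tau<\tau'$, with data $\alpha,u,v$ and $\alpha',u',v'$. Then $\alpha'/\alpha=b^s/\beta^{s'}$, where $s'\gg\zeta$ and $\beta^{s'}\ll2^{B\zeta}$, and
\[
\frac{b^s}{\beta^{s'}}-\frac{u'v}{uv'}\ll2^{-L/8}.
\]
If this difference were nonzero, its absolute value would be $\gg2^{-B\zeta-12K}$, which is impossible because $B\zeta+12K=o(L)$. So it is zero, and every $p$-adic valuation of $b^s/\beta^{s'}$ is $\ll K$. The vectors of valuations of $b$ and $\beta$ are linearly independent, whence $s'\ll K$. This contradicts $s'\gg\zeta$. Thus each of the fewer than $B$ bases fails at most once.
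\end{proof}

\begin{construction}\label{con:sep}\rm
Given $\beta\in\cB$ and $\rho\in\Z/R\Z$, take $\tau$ and $P_b$ from Lemma \ref{lem:gap}. Choose $j_*\equiv\rho$ with $0\le j_*-e_\beta(\tau)<R$, and put $\ell=\beta^{-j_*}$. Then $j_*\in J_\beta(t)$, $\ell\asymp2^{-\tau}$, and
\[
2^{-t-3L/4}\le\ell\le2^{-t-L/3}.
\]
The {\sl cells} are the intervals $C_n=[n\ell,(n+1)\ell)$. We abbreviate $f[C_n]$ to $f[n]$, and polynomials act on $f$ through this sequence.

The number $Q=P_\beta/\ell\asymp2^{3K}$ is an integer. For $b\ne\beta$, solve a linear congruence modulo $v$ to find $0\le z<v$ such that $\ell/P_b+zP_\beta/P_b$ is within $3/v$ of an integer. Since $P_b\asymp2^{3K}\ell$, the integer $p_b=1+Qz$ satisfies
\begin{equation}\label{eq:period}
p_b\equiv1\pmod Q,\qquad \dist(p_b\ell,P_b\Z)\le\eta^2\ell .
\end{equation}
With $S_i$ from Lemma \ref{lem:poly} for $\sigma=|\cB|$, define
\[
\nu_i=S_i(X^{2^i})\prod_{b\ne\beta}(X^{2^ip_b}-1),\qquad \nu=\sum_{i<K}\nu_i\cdot(X^{2^i}-1).
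\]
Let $D$ consist of $0$ and the exponents occurring in the $\nu_i$. Let $Z_b=b^{-e_b(\tau-2K)}\Z$, and put
\[
\chi(y)=\sum_{\delta\in D}\sum_{b\in\cB}\one\big[\dist(y+\delta\ell,Z_b)\le2^K\ell\big].
\]
\end{construction}

The construction takes $k^{O(1)}$ steps. We have $\nu(1)=0$ and $\|\nu\|\ll1$. The polynomials $\nu_i$ and $\nu$ have degree at most $2^{L/6}$, and $\nu$ has $\ll k$ terms. The function $\chi$ is a sum of $\ll k$ periodic indicators, each of period $\asymp2^{2K}\ell$ and mean $\ll\eta$.

\begin{theorem}\label{thm:sep}
If $G$ is a fair function bounded by $M$, and $n\not\equiv-1\pmod\beta$, then
\[
\big|(\nu G)[n]-\big(g_{\beta,j_*}(n+1)-g_{\beta,j_*}(n)\big)\big|\le kM(\eta+\chi[n]).
\]
\end{theorem}

\begin{proof}
Split each $G_b$ into a {\sl coarse} part, made of the terms with $j\le e_b(\tau-2K)$, and a {\sl fine} part. The coarse part is constant between consecutive points of $Z_b$. By \eqref{eq:gap}, the fine part has period $P_b$.

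Suppose that $\chi[n]<1$. Then, for $\delta\in D$, no point of any $Z_b$ lies in the union of the cells $C_{n+\delta},\ldots,C_{n+\delta+2^{K-1}}$. Hence $\nu$ and $X-1$ annihilate every coarse part at $n$. If instead $\chi[n]\ge1$, their values on the coarse parts are $\ll M\le M\chi[n]$.

Let $b\ne\beta$ and $i<K$. By \eqref{eq:period}, $2^ip_b\ell$ is within $\eta\ell$ of a period of the fine part of $G_b$. So $X^{2^ip_b}-1$ maps that part to a sequence bounded by $2M\eta$, and $\nu$ maps it to a sequence that is $\ll M\eta$.

The fine part of $G_\beta$ gives a sequence of period $Q$, on which $X^{p_b}$ acts as $X$. By Lemma \ref{lem:poly}, $\nu$ acts on it as $X-1$ does, with error $\ll M\eta$.

Together these give $(\nu G)[n]-(G_\beta[n+1]-G_\beta[n])\ll M(\eta+\chi[n])$. The terms of $G_\beta$ with $j>j_*$ have mean zero on each cell. Those with $j<j_*$ are constant on $C_n\cup C_{n+1}$, because $n\not\equiv-1\pmod\beta$. Only the term $j=j_*$ remains.
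\end{proof}

The proof also shows that, modulo $X^Q-1$, the polynomial $\nu$ is within $o(1)$ of $X-1$. In particular $\nu\ne0$.

\section{A Gain in Every Block}\label{sec:gain}

For a function $f$ on $\Z$, in base $b$, put $\partial f(n)=f(n+1)-f(n)$ if $n\not\equiv-1\pmod b$, and $\partial f(n)=0$ otherwise. The table $|\partial g_{b,j}|$ is too expensive to maintain, since changing one entry of a short table $a_{b,j,l}$ changes many of its entries. We therefore divide the word lengths into $m$ {\sl bands} and keep the tables
\[
A_{b,\rho,s}=\sum_{(s-1)r_b<l\le sr_b}\partial a_{b,\rho,l}\qquad(1\le s\le m),
\]
of period $q_b^s$, together with their absolute values. A change to one entry of $a_{b,\rho,l}$ changes at most $2q_b$ entries of these.

\begin{theorem}\label{thm:gain}
Let $G$ be a fair function bounded by $M$, and let $W=\max_{b,\rho,l}\E|a_{b,\rho,l}|$. Let $\Lambda$ be a sum of $k^{O(1)}$ nonnegative elementary functions whose maxima sum to at most $M$. Given the tables of $G$ and $\Lambda$ and the tables $|A_{b,\rho,s}|$, we can find in $4^{k/m}k^{O(1)}$ steps a clean interval $I_{t+L}\subseteq I_t$ with
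\[
(G+\Lambda)[I_{t+L}]\le(G+2\Lambda)[I_t]-\frac{W}{4^m\log k}+2^{-5k}M .
\]
\end{theorem}

\begin{proof}
Call a quantity {\sl negligible} if its absolute value is at most $k^{O(1)}\eta M$. Choose $(\beta,\rho,s)$ to maximize $4^s\,\E|A_{\beta,\rho,s}|$. Apply Construction \ref{con:sep} to $\beta$ and $\rho$, and write $q=q_\beta$ and $A_h=A_{\beta,\rho,h}$.

\begin{claim}\label{cl:W}
$W\ll4^m\,\E|A_s|$.
\end{claim}

Let $a=a_{b,\rho',l}$, and let $A$ be its band. Since $a$ sums to zero over its last digit, $\E|a|\le b\,\E|\partial a|$. For $l'\ge2$, the function $\partial a_{b,\rho',l'}$ still sums to zero over its first digit. So averaging $A$ over residue classes modulo $b^l$ keeps exactly its summands with $l'\le l$. Thus $\partial a$ is one such average, or the difference of two, and $\E|\partial a|\le2\,\E|A|\le2\cdot4^m\,\E|A_s|$. This proves the claim.

\medskip
For $h\ge1$ let $\Pi_h=q^{-1}\sum_{0\le c<q}X^{cq^h}$. This operator fixes $A_1,\ldots,A_h$. It annihilates $A_{h+1}$, because for each $l$ in that band the shifts $cq^h$ cover evenly a subgroup of $\Z/\beta^l\Z$ that contains $\beta^{l-1}$. Put $U=\Pi_1$ if $s=1$, and $U=(1-\Pi_{s-1})\Pi_s$ if $s>1$. Then $\|U\|\le2$, all exponents of $U$ are multiples of $\beta$, and
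\[
U\partial g_{\beta,j_*}=A_s+U\sum_{h\ge s+2}A_h .
\]
Let $\theta=U\nu$, and define
\[
\Gamma(n)=|A_s(n)|-\Big(|U|\sum_{h\ge s+2}|A_h|\Big)(n)-kM\big(2\eta+(|U|\chi)[n]\big).
\]
Then $|(\theta G)[n]|\ge\Gamma(n)$ for all $n$. For $n\not\equiv-1\pmod\beta$ this follows from Theorem \ref{thm:sep}, and for the other $n$ we have $\Gamma(n)\le0$.

Put $F=G+\Lambda$, $\mu=|\theta|/\|\theta\|$, $\Theta=1+\|\theta\|\ll1$, and
\[
Z(n)=\big(\mu(G+2\Lambda)\big)[n]-\Gamma(n)/\Theta .
\]

\begin{claim}\label{cl:min}
For each $n$, some exponent $\delta$ of $\theta$ has $F[n+\delta]\le Z(n)$.
\end{claim}

Let $F_0$ be the least of the numbers $F[n+\delta]$. Since $\theta(1)=0$,
\[
|(\theta F)[n]|=|(\theta(F-F_0))[n]|\le\Theta\,\big((\mu F)[n]-F_0\big).
\]
Since $\Lambda\ge0$, we also have $|(\theta F)[n]|\ge\Gamma(n)-\Theta\,(\mu\Lambda)[n]$. The claim follows.

\medskip
All shifts occurring in $Z$ are less than $2^{L/5}$ cells, while $I_t$ has the length of at least $2^{L/3}$ cells. Let $\mathcal N$ be an interval of indices $n$ for which all these shifts of $C_n$ lie in $I_t$, omitting only $O(2^{L/5})$ of the cells that meet $I_t$.

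\begin{claim}\label{cl:mean}
Up to a negligible error, the mean of $Z$ on $\mathcal N$ is at most $(G+2\Lambda)[I_t]-W/(4^m\log k)$.
\end{claim}

For each $\delta$, the mean of $(G+2\Lambda)[n+\delta]$ on $\mathcal N$ differs negligibly from $(G+2\Lambda)[I_t]$. The periodic functions in $\Gamma$ have periods of at most $2^{3K}$ cells, so their means on $\mathcal N$ may be replaced by their means over a period. The last term of $\Gamma$ then becomes negligible. By the choice of $s$, the other two contribute at least
\[
\E|A_s|\Big(1-2\sum_{h\ge2}4^{-h}\Big)=\tfrac56\,\E|A_s| .
\]
Now use Claim \ref{cl:W} and the fact that its implied constant, like $\Theta$, is $(\log k)^{o(1)}$.

\medskip
By Lemma \ref{lem:base}, the mean of $Z$ on any subinterval of $\mathcal N$ can be computed with negligible error in $q^2k^{O(1)}$ steps. Bisect $\mathcal N$ repeatedly, keeping the part with the smaller computed mean. After $O(L)$ rounds we have an index $n$ at which $Z$ exceeds its mean on $\mathcal N$ by at most a negligible amount. Trying each exponent $\delta$ of $\theta$ and using Claim \ref{cl:min}, we find a cell $C\subseteq I_t$ such that, up to a negligible error, $F[C]$ is at most the bound in Claim \ref{cl:mean}.

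It remains to pass to a clean dyadic interval. Let
\[
\chi'(y)=\sum_{b\in\cB}\one\big[\dist(y,b^{-e_b(t+L-K)}\Z)\le2^{-t-L}\big].
\]
The periods here are shorter than $C$, so $\chi'[C]\ll\eta$. The dyadic intervals of length $2^{-t-L}$ inside $C$ cover all but a fraction $O(2^{-L/4})$ of it. A second bisection finds one of them, $I_{t+L}$, for which $(F+5M\chi')[I_{t+L}]$ exceeds $F[C]$ by at most a negligible amount. Since $|F|\le2M$, this forces $\chi'[I_{t+L}]<1$, so $I_{t+L}$ is clean. The accumulated error is at most $k^{O(1)}2^{-6k}M\le2^{-5k}M$, and $q^2\le B^24^{k/m}$ gives the time bound.
\end{proof}

\section{Absolutely Normal Numbers}\label{sec:main}

We apply Theorem \ref{thm:gain} to the gradient of the potential $\Phi_t=\sum_id_{t,i}^{2k}/(2k)$. The function $\Lambda$ pays for the second-order terms of the current block and of the next one.

\begin{construction}\label{con:main}\rm
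Let $\Delta=4^mk^4\lceil\log k\rceil^4$ and $\kappa=10kL$. All counters are zero at the start of epoch $k$. In block $t$ put
\[
w_i=d_{t,i}^{2k-1},\qquad \gamma_i=\max(|d_{t,i}|,\Delta)^{2k-2},\qquad
\Omega=\Delta^{2k-1}+\max_{b,\rho,l}\E|w_{b,\rho,l}|,
\]
where $w_{b,\rho,l}$ is the function $u\mapsto w_{(b,\rho,l,u)}$. Define
\[
G_t=\sum_iw_i\psi_{t,i},\qquad \Lambda_t=\kappa\sum_i\gamma_iH_{t,i},\qquad \Lambda_t'=\kappa\sum_i\gamma_iH_{t+L,i}.
\]
Obtain $I_{t+L}$ from Theorem \ref{thm:gain} with $G=G_t$, $\Lambda=\Lambda_t+6\Lambda'_t$, and $M=2^{3k}\Omega$. Output the $L$ new bits, and add $\tilde v_t$ to the counters.
\end{construction}

Here $G_t$ is fair, with $a_{b,\rho,l}$ equal to the projection of $w_{b,\rho,l}$ onto $V_l$. We have $|w_i|\le2^{2k}\Omega$ and
\begin{equation}\label{eq:gamma}
\gamma_i\le|w_i|/\Delta+\Delta^{2k-2},
\end{equation}
so $M$ satisfies the hypotheses of Theorem \ref{thm:gain}.

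\begin{lemma}\label{lem:pot}
Throughout the epoch, $|d_{t,i}|\le2\Delta$.
\end{lemma}

\begin{proof}
Fix a block $t$, and write $I=I_t$, $I'=I_{t+L}$, and $d_i=d_{t,i}$.

We first bound the gain from below. On each group of words, $(a_i)$ is the orthogonal projection of $(w_i)$, and by (V1) the vector $(d_i)$ lies in the range of that projection. Summing over the group gives $\sum a_id_i=\sum w_id_i=\sum d_i^{2k}$. Hence $\sum|a_i|\ge\max|w_i|\ge b^{-2}\sum|w_i|$ on each group, and
\begin{equation}\label{eq:W}
W\ge B^{-2}(\Omega-\Delta^{2k-1}).
\end{equation}

Next, $|v_{t,i}|\le H_{t,i}[I]+H_{t,i}[I']\le4L$, so $|\tilde v_{t,i}|\le5L$. Since $\Delta\ge20kL$, we have $(\max(|d_i|,\Delta)+5L)^{2k-2}\le2\gamma_i$. It follows that $\Lambda_{t+L}\le2\Lambda_t'$. By Taylor's theorem and (V3), it also follows that
\begin{align*}
\Phi_{t+L}-\Phi_t&\le\sum_i\big(w_i\tilde v_{t,i}+\kappa\gamma_i|\tilde v_{t,i}|\big)\\
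&\le G_t[I']-G_t[I]+\Lambda_t[I']+\Lambda_t[I]+\eta M .
\end{align*}
Theorem \ref{thm:gain} gives
\[
G_t[I']-G_t[I]+\Lambda_t[I']+6\Lambda'_t[I']\le2\Lambda_t[I]+12\Lambda'_t[I]-\frac W{4^m\log k}+2^{-5k}M .
\]
Therefore $\Psi_t=\Phi_t+3\Lambda_t[I_t]$ satisfies
\begin{equation}\label{eq:Psi}
\Psi_{t+L}-\Psi_t\le12\Lambda_t'[I]-\frac W{4^m\log k}+2^{1-2k}\Omega .
\end{equation}

The function $\Lambda'_t/\kappa$ is a sum of $\ll kL$ terms $h(\fl{b^jy})$, where $h=\sum_u\gamma_{(b,\rho,l,u)}|\varphi_u|$ and $j\in J_b(t+L)$. By \eqref{eq:gamma}, $\E h\le4\Omega/\Delta$. Each term has period $\ll2^{2k+K-L}|I|$, so its mean over $I$ is at most $2\,\E h$. Thus
\[
\Lambda'_t[I]\ll\frac{k^2L^2\,\Omega}{\Delta}\ll\frac{\Omega}{4^m(\log k)^2}.
\]
Insert this and \eqref{eq:W} into \eqref{eq:Psi}. Since $4^m\le2^k$, the total coefficient of $\Omega$ is negative, and so $\Psi_{t+L}-\Psi_t\le\Delta^{2k-1}$.

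At the start of the epoch $\Psi\le k^{O(1)}\Delta^{2k-2}\le2^k\Delta^{2k-1}$, and there are fewer than $2^k$ blocks. Hence $d_{t,i}^{2k}\le2k\cdot2^{k+1}\Delta^{2k-1}\le(2\Delta)^{2k}$ at all times.
\end{proof}

\begin{theorem}\label{thm:trade}
Construction \ref{con:main} completes epoch $k$ in $2^k4^{k/m(k)}k^{O(1)}$ steps. For every integer $b\ge2$, the number $x$ that it computes satisfies
\[
N\,D_N(x,b)=O_b\big(4^{m(k)}k^7\big),\qquad\text{where }k=\fl{\log(N\log b)} .
\]
\end{theorem}

\begin{proof}
By (V2) and Lemma \ref{lem:pot}, all table entries have $k^{O(1)}$ bits. Every table is constant at the start of the epoch. Each block changes $k^{O(1)}$ counters, hence $k^{O(1)}$ entries of the tables of $w$, $G$, and $\Lambda$, and $2^{k/m}k^{O(1)}$ entries of the band tables. Lemma \ref{lem:base} and Theorem \ref{thm:gain} now give the time bound.

Every integer $b\ge2$ is at most $B$, and is a power of an element of $\cB$, in all but finitely many epochs. By Lemmas \ref{lem:disc} and \ref{lem:pot}, each such epoch $k'$ contributes at most $4^{m(k')}k'^{\,6}$ to $N D_N(x,b)$, whether all or only part of its range of exponents is used. Sum over $k'\le k$.
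\end{proof}

\begin{theorem}[Main Theorem]\label{thm:main}
There are absolutely normal numbers $x$ and $x'$, and deterministic algorithms that output their binary expansions online, with the following properties.
\begin{enumerate}
\item The first $n$ bits of $x$ are output in $n\,\polylog(n)$ steps, and for every $b\ge2$,
\[D_N(x,b)=O_b\big(N^{-1+3/\log\log N}\big).\]
\item The first $n$ bits of $x'$ are output in $O(n^{1+5/\log\log n})$ steps, and for every $b\ge2$,
\[D_N(x',b)=O_b\big((\log N)^8/N\big).\]
\end{enumerate}
\end{theorem}

\begin{proof}
For 1, take $m=\fl{k/\log k}$ in Theorem \ref{thm:trade}. Then $4^{k/m}=k^{2+o(1)}$ and $4^m\le2^{2k/\log k}$. For 2, take $m=\fl{(\log k)/2}$. Then $4^m\le k$ and $4^{k/m}=2^{(4+o(1))k/\log k}$.
\end{proof}

\section{Speed Alone}\label{sec:fast}

If no rate of convergence is required, the polylogarithmic factor in the running time can be brought down almost to $\log n$. We use the theorem of Harvey and van der Hoeven \cite{HH} that a multitape Turing machine can multiply $n$-bit integers in $O(n\log n)$ steps. Selecting digits by the mean square of Weyl sums goes back to Schmidt \cite{Sch62} and Levin \cite{Lev79}. The point here is that very few candidates suffice, and that no long number is ever converted from one radix to another. The notation of this section is independent of the preceding ones.

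\begin{theorem}
For every computable nondecreasing unbounded $f\ge1$, some multitape Turing machine prints the first $n$ bits of an absolutely normal number in $O(f(n)\,n\log n)$ steps.
\end{theorem}

\begin{proof}
Let $B=B(k)\ge2$ tend to infinity very slowly, as specified below. Stage $k$ starts with a multiple $x_k\in[0,1)$ of $2^{-n}$, where $n=2^k$; the first few $x_k$ are $0$. Let $p$ be the least prime above $2^{B^8}$. For $2\le b\le B$ choose integers $s_b,s_b'$ with
\[
B2^n\le b^{s_b}\le B^42^n,\qquad B^{-3}2^{2n-k}\le b^{s'_b}\le2^{2n-k},
\]
and split $[s_b,s_b']$ into $B$ nearly equal intervals $J$ of integers, each of length at least $B^7$. The candidates are
\[
y_a=x_k+\sum_{b=2}^B\frac{a_b}{p\,b^{s_b}}\in[x_k,x_k+2^{-n}),\qquad a\in\{0,\ldots,p-1\}^{B-1}.
\]
For $1\le h\le B$ let $E_{b,h,J}(a)=|J|^{-1}\sum_{j\in J}\exp(2\pi ihb^jy_a)$. Averaging over $a_b$ shows that the mean of $|E_{b,h,J}|^2$ is at most the proportion of pairs $j,j'\in J$ with $b^j\equiv b^{j'}\pmod p$. The order of $b$ modulo $p$ is at least $\log p/\log b\ge B^7$, so this proportion is at most $2B^{-7}$. There are at most $B^3$ triples $(b,h,J)$, so some $a$ has all $|E_{b,h,J}(a)|\le2B^{-2}$. Computing all these averages to within $B^{-2}$, we find an $a$ with all $|E_{b,h,J}(a)|\le4B^{-2}$. Put $x_{k+1}=2^{-2n}\fl{2^{2n}y_a}$, and print its $n$ new bits.

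The limit $x$ satisfies $b^j|x-y_a|\le2^{-k}$ for $j\le s'_b$. Fix $b$ and $h$. The intervals $J$ from all stages cover all but $O_b((\log N)^2)$ of the integers $j<N$. Those that meet $[0,N)$ have length $o(N)$, and the averages of $\exp(2\pi ihb^jx)$ over them tend to $0$ with the stage. By Weyl's criterion, $x$ is absolutely normal.

For the time bound, note that integers with $O_B(n)$ digits in radix $b\le B$ can be multiplied in $O_B(n\log n)$ steps. To do so, cut them into pieces of $k$ digits, convert each piece to binary by the schoolbook method, pack the pieces with zero padding, multiply by \cite{HH}, and convert the resulting coefficients back. Division, by Newton's iteration, and the computation of powers with $O_B(n)$ digits, by repeated squaring, then have the same cost \cite{BZ}.

For each $b\le B$, compute the integer $2^nx_k$ directly in radix $b$ by replaying the stored choices of the earlier stages. The costs form a geometric series with sum $O_B(n\log n)$. A further $O_B(1)$ operations in radix $b$ give the first $s_b'+O(\log B)$ digits of every $y_a$. A scan of these digits gives the averages. So stage $k$ costs at most $c(B)\,n\log n$ steps, for a computable increasing function $c$. By simulating $f$ and $c$ for $k$ steps we can define a nondecreasing unbounded $B(k)$ such that $c(B(k))\le\min(k,f(2^k))$ and $B(k)\le k$ for large $k$. Summing over the stages completes the proof.
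\end{proof}

\section{Open Problem}\label{sec:open}

Is there a number computable in nearly linear time whose discrepancy is $\polylog(N)/N$ in every base? Each part of Theorem \ref{thm:main} misses this by a factor of the form $N^{O(1/\log\log N)}$, in the discrepancy or in the time. The loss arises in Section \ref{sec:gain}. The operator $U$ removes all earlier bands but only one later band, and dominating the others costs a constant factor per band. A way to maintain a good lower bound on $|\partial g_{b,j}|$ across all word lengths, at polylogarithmic cost per update, would remove the loss. We also leave open whether a multitape Turing machine can compute an absolutely normal number in linear time.

\end{document}
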